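\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BG}{\mathbb G}
\newcommand{\BV}{\mathbb V}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CR}{\mathcal R}
\newcommand{\Bl}{\on{Bl}}
\newcommand{\St}{\on{St}}
\newcommand{\td}{\on{td}}
\newcommand{\Odd}{\on{Odd}}

\begin{document}

\title{Birational invariants of families and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

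\begin{abstract}
By a theorem of Hirzebruch, the only birationally invariant Chern numbers are the multiples of the Todd genus.
We solve the corresponding problem for families and for group actions:

\smallskip

\noindent(i) We find all polynomials in the Chern classes whose integrals along the fibers of smooth projective
families of $n$-folds are unchanged by blow-ups. For $n\geq 4$ there is only the Todd class. For $n=2,3$, every
cusp form of weight $k+2$ for $SL_2(\BZ)$ gives a further class in $H^{2k}$;

\noindent(ii) We show that the same polynomials give exactly the equivariant Chern numbers that are birational
invariants of finite group actions;

\noindent(iii) We identify the new classes with a cuspidal part of the elliptic genus of the family, and deduce
that for surfaces they depend only on the birational type of the generic fiber.
\end{abstract}

\maketitle

\tableofcontents

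\section*{Introduction}

\ssec{What is proved here?}

\sssec{}

Let $n\geq 2$. A classical theorem, which goes back to \cite{Hi} (see also \cite{Ro}), says that a linear
combination of Chern numbers is a birational invariant of smooth complex projective $n$-folds only if it is a
multiple of the Todd genus $\chi(X,\CO_X)$.

\medskip

A polynomial $f\in\BZ[c_1,\dots,c_n]$ of degree $n+k$ with $k>0$ does not define a number. It does define an
invariant once the variety moves in a family or carries a group action.

\sssec{}

By a \emph{family of $n$-folds} we mean a smooth projective morphism $\pi:X\to B$ with connected $n$-dimensional
fibers, where $B$ is a smooth connected quasi-projective variety. Set
$$\kappa_f(X/B):=\pi_*\,f(T_{X/B})\in H^{2k}(B,\BZ).$$
These are the generalized Miller--Morita--Mumford classes.

\medskip

For a finite group $G$, by a \emph{$G$-variety} we mean a smooth connected projective variety $X$ with a faithful
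action of $G$. If $\dim X=n$, integration in equivariant cohomology defines the equivariant Chern number
$$\kappa^G_f(X)\in H^{2k}(G,\BZ).$$

\medskip

The problem is to decide for which $f$ these classes are birational invariants.

\sssec{}

Let $\td_{n+k}$ be the component of degree $n+k$ of the Todd class of a bundle of rank $n$. Its fiber integral is
$\on{ch}_k(R\pi_*\CO_X)$, which is a birational invariant. In view of Hirzebruch's theorem one might expect
that there is nothing else.

\medskip

This turns out to be true for $n\geq4$ and false for $n=2,3$. The first exception for surfaces is
\begin{equation} \label{e:first}
c_1^2\,c_2^2\,(c_1^2-4c_2)(2c_1^2-9c_2)(2c_1^2+c_2),
\end{equation}
and it comes from the cusp form $\Delta$ of weight $12$.

\sssec{}

Let $W_k$ be the space of homogeneous polynomials $R\in\BQ[a,b]$ of degree $k$ that are symmetric, are odd in each
variable, and satisfy
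\begin{equation} \label{e:period}
R(a,b)=R(a+b,b)+R(a,a+b).
\end{equation}
This is the space of \emph{odd period polynomials}. By the Eichler--Shimura theorem, $W_k\otimes\BC$ is isomorphic
to the space $S_{k+2}$ of cusp forms of weight $k+2$ for $SL_2(\BZ)$.

\medskip

For $R\in W_k$ define a polynomial in $c_1,\dots,c_n$, in terms of the Chern roots $a_1,\dots,a_n$, by
$$f_R:=c_n\cdot\sum_{i<j}R(a_i,a_j).$$
For example, $W_{10}$ is spanned by
$$R_\Delta=4a^9b-25a^7b^3+42a^5b^5-25a^3b^7+4ab^9,$$
and for $n=2$ the polynomial $f_{R_\Delta}$ is \eqref{e:first}.

\begin{mainthm} \label{t:main}
Let $n\geq2$ and $k\geq 0$, and let $f\in\BZ[c_1,\dots,c_n]$ be homogeneous of degree $n+k$. The following
conditions are equivalent:

\smallskip

\noindent{\em(i)} For every family of $n$-folds $X\to B$ and every closed subvariety $Z\subsetneq X$ smooth over
$B$, we have $\kappa_f(\Bl_ZX/B)=\kappa_f(X/B)$ in $H^{2k}(B,\BQ)$.

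\smallskip

\noindent{\em(ii)} The same equality always holds in $H^{2k}(B,\BZ)$.

\smallskip

\noindent{\em(iii)} For every finite group $G$, the class $\kappa_f^G$ takes the same value on any two
$n$-dimensional $G$-varieties that are equivariantly birational.

\smallskip

\noindent{\em(iv)} We have $f=\lambda\cdot\td_{n+k}+f_R$ with $\lambda\in\BQ$ and $R\in W_k$, where $R=0$ if
$n\geq4$.
\end{mainthm}

We also show that distinct pairs $(\lambda,R)$ give distinct invariants. So the invariants with values in $H^{2k}$
form a group of rank $1+\dim S_{k+2}$ for $n=2,3$, and of rank $1$ for $n\geq4$. The case $k=0$ is Hirzebruch's
theorem.

\sssec{}

Two families can be birational over $B$ without being visibly related by blow-ups with centers smooth over $B$.
In all dimensions but one, we prove invariance in this stronger sense as well:

\begin{thm} \label{t:strong}
Let $n\neq3$. Then the conditions of Theorem~\ref{t:main} are also equivalent to:

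\smallskip

\noindent{\em(v)} If $X$ and $X'$ are families of $n$-folds that are birational over $B$, then
$\kappa_f(X/B)=\kappa_f(X'/B)$ in $H^{2k}(B,\BQ)$.
\end{thm}

For $n=3$, condition (v) implies (iv), but we do not know whether the polynomials $f_R$ satisfy (v).

\ssec{Why do the cusp forms disappear in dimension four?}

\sssec{}

Write $f$ in terms of Chern roots and put $F=f/(a_1\cdots a_n)$. Each of the conditions (i)--(iii) leads to the
functional equation
\begin{equation} \label{e:FE}
F(a_1,a_2,a_3,\dots)=F(a_1,a_2-a_1,a_3,\dots)+F(a_1-a_2,a_2,a_3,\dots).
\end{equation}
In two variables this is essentially \eqref{e:period}. A period polynomial extends to a solution in three
variables for reasons of parity.

\medskip

An extension to four variables would be forced to have a pole. Its residue would be a solution in three variables
that is odd in each variable. The heart of the paper is Theorem~\ref{t:three}, which says that there are no such
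solutions of positive degree. The whole classification follows from it.

\sssec{}

Theorem~\ref{t:three} is proved in two steps. First, the residues of odd solutions form a space of period
functions that is stable under the Hecke operators, and on which one particular period vanishes. For an
eigenform this period is the value of a convergent Euler product. So there are no residues.

\medskip

Second, an odd solution without poles is a linear functional on the top cohomology of $SL_3(\BZ)$ with coefficients
in a symmetric power. This representation is not self-dual, so its cohomology is detected on the boundary, where
it is easily seen to vanish in the relevant degree.

\ssec{Relation to earlier work}

\sssec{}

Hirzebruch's theorem has been extended to higher Todd genera, which involve the fundamental group of a single
variety, see \cite{Ro,BlW}. For \emph{multiplicative} classes, compatibility with blow-ups can be analyzed by
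torus localization and singles out the Todd class, see \cite{We}. The classes $f_R$ are not multiplicative. We
know of no earlier classification for $k>0$.

\sssec{}

The closest precedent is the work of Kontsevich, Pestun and Tschinkel \cite{KPT}. They impose the relation
\eqref{e:FE} on symbols whose entries are characters of a finite abelian group. They obtain equivariant birational
invariants, and relate them to modular forms of weight two and to the cohomology of arithmetic groups. The idea of
letting Hecke operators act on blow-up relations by summation over lattices is theirs. We use it for rational
functions in place of symbols, and the point is to control the poles.

\medskip

Section~\ref{s:elliptic} uses the fact that products of Eisenstein series satisfy the period relations, which
comes from \cite{Za,BG}, and the change of variables formula for elliptic classes from \cite{BL,Wa}. Let us also
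mention a similar phenomenon in convex geometry: lattice polygons carry tensor valuations that do not come from
Ehrhart theory, see \cite{LS,FLR}.

\ssec{Contents}

\sssec{}

In Sect.~\ref{s:blowup} we compute the effect of a blow-up on $\kappa_f$ and show that (iv) implies (i)--(iii).
In Sect.~\ref{s:converse} we deduce the converse from the classification of the solutions of \eqref{e:FE}.

\medskip

In Sect.~\ref{s:FE} we reduce this classification to Theorem~\ref{t:three}, which is proved in
Sect.~\ref{s:three}. The cohomological input is known, and its proof is recalled in Appendix~\ref{s:SL3}.

\medskip

In Sect.~\ref{s:elliptic} we relate the classes $f_R$ to the elliptic genus and prove Theorem~\ref{t:strong}.

\sssec{Conventions}

All varieties are over $\BC$. We identify polynomials in $c_1,\dots,c_n$ with symmetric polynomials in
$a_1,\dots,a_n$, and $F$ always stands for $f/(a_1\cdots a_n)$. We use the notation $\kappa_f$ also for $f$ with
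rational coefficients and for morphisms with disconnected fibers. We write $\kappa_R$ for $\kappa_{f_R}$. It is
zero in relative dimension $\leq1$.

\section{The new invariants} \label{s:blowup}

This section contains the construction half of Theorem~\ref{t:main}.

\ssec{The blow-up formula}

\sssec{}

Let $2\leq r\leq n$, and let $x=(x_1,\dots,x_r)$ and $y=(y_1,\dots,y_{n-r})$. For a symmetric function $F$ of $n$
variables set
$$\delta_rF(x;y):=\sum_{i=1}^rF\bigl(x_i,(x_j-x_i)_{j\neq i},y\bigr)-F(x,y).$$
We abbreviate $\delta:=\delta_2$, so that \eqref{e:FE} reads $\delta F=0$. Put
$$D_rf:=y_1\cdots y_{n-r}\cdot\delta_rF.$$

\begin{prop} \label{p:blowup}
Let $f\in\BZ[c_1,\dots,c_n]$ be homogeneous of degree $n+k$. Then $D_rf$ is a polynomial with integer coefficients
of degree $n-r+k$, symmetric in $x$ and in $y$. If $X\to B$ is a family of $n$-folds and $Z\subset X$ is smooth
over $B$, of pure codimension $r$ and with normal bundle $N$, then
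$$\kappa_f(\Bl_ZX/B)-\kappa_f(X/B)=(\pi|_Z)_*\,D_rf(N;T_{Z/B})\quad\text{in }H^{2k}(B,\BZ).$$
\end{prop}

The proof is given in Sect.~\ref{ss:proof blowup}. We first apply the formula.

\ssec{Two solutions}

\sssec{} \label{sss:Todd}

For the total Todd class we have $F=\prod_i(1-e^{-a_i})^{-1}$. The partial fraction decomposition
$$\prod_{i=1}^r\frac1{1-tu_i}=\sum_{i=1}^r\frac{1}{(1-tu_i)\prod_{j\neq i}(1-u_j/u_i)},$$
evaluated at $t=1$ and $u_i=e^{-x_i}$, shows that $\delta_rF=0$. Hence $D_r\td_{n+k}=0$ for all $r$ and $k$.

\sssec{}

For a function that is symmetric and odd in each variable, \eqref{e:period} is equivalent to each of the relations
\begin{equation} \label{e:period 2}
R(a,b)=R(a,b-a)+R(a-b,b),
\end{equation}
\begin{equation} \label{e:period 3}
R(u,v)+R(v,w)+R(w,u)=0\quad\text{for }u+v+w=0.
\end{equation}

In every dimension, the class $\kappa_R$ behaves under blow-ups as the Euler characteristic does:

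\begin{thm} \label{t:additive}
For $R\in W_k$ we have $D_rf_R(x;y)=(r-1)f_R(y)$. Consequently,
$$\kappa_R(\Bl_ZX/B)=\kappa_R(X/B)+(r-1)\,\kappa_R(Z/B).$$
\end{thm}

\begin{proof}
Here $F=\sum_{i<j}R(a_i,a_j)$. We sort the terms of $\sum_iF(x_i,(x_j-x_i)_{j\neq i},y)$ into four groups.

\smallskip

The terms with two $y$'s add up to $r\sum_{l<l'}R(y_l,y_{l'})$.

\smallskip

The terms in which $y_l$ is the only $y$ add up to $\sum_iR(x_i,y_l)+\sum_{i\neq j}R(x_j-x_i,y_l)$. The second sum
vanishes since $R$ is odd.

\smallskip

The terms $R(x_i,x_j-x_i)$ add up to $\sum_{i<j}R(x_i,x_j)$, by \eqref{e:period 2}.

\smallskip

There remain the terms $R(x_j-x_i,x_l-x_i)$. Put $u=x_j-x_i$, $v=x_l-x_j$, $w=x_i-x_l$. The three terms attached to
the set $\{i,j,l\}$ are $-R(w,u)$, $-R(u,v)$ and $-R(v,w)$, and they cancel by \eqref{e:period 3}.

\smallskip

Subtracting $F(x,y)$, we obtain $\delta_rF=(r-1)\sum_{l<l'}R(y_l,y_{l'})$.
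\end{proof}

\sssec{Proof that (iv) implies (i), (ii) and (iii)}

If $n\leq3$, then $n-r\leq1$, so $D_rf_R=0$. Thus (iv) implies that $D_rf=0$ for all $r$. Now
Proposition~\ref{p:blowup} gives (ii), and hence (i).

\medskip

Let $G$ be a finite group. Choose an open subset $U$ of a representation of $G$, on which $G$ acts freely and whose
complement has large codimension. Then $H^{2k}(G,\BZ)=H^{2k}(U/G,\BZ)$, and $\kappa^G_f(X)$ is the class
$\kappa_f$ of the family $(X\times U)/G\to U/G$. By (ii), it is unchanged by blow-ups along smooth invariant
centers. By equivariant weak factorization (\cite{AKMW,AT}), any two equivariantly birational $G$-varieties are
joined by a chain of such blow-ups and their inverses. This gives (iii). \qed

\sssec{Example}

Consider a family of K3 surfaces. Then $s=a_1+a_2$ comes from $B$, and $\on{ch}(R\pi_*\CO_X)=1+e^s$. Multiplying
the Riemann--Roch formula by $1-e^{-s}$, we find that for odd $i$,
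$$\pi_*\bigl(c_2\cdot(a_1^i+a_2^i)\bigr)=\frac{2(i+1)}{B_{i+1}}\,s^i,$$
where $B_{i+1}$ is the Bernoulli number. Since $R(a_1,a_2)=R(a_1,s)+R(a_2,s)$, we get
$$\kappa_{R_\Delta}=(4\cdot24+25\cdot240+42\cdot504+25\cdot480+4\cdot264)\,s^{10}=8!\cdot s^{10}.$$

\ssec{Proof of Proposition~\ref{p:blowup}} \label{ss:proof blowup}

\sssec{}

Let $\mu:X'\to X$ be the blow-up, let $j:\BP(N)\to X'$ be the exceptional divisor, and let $e=c_1(\CO(-1))$ be the
class of its normal bundle. Consider the ring of pairs $(u,h)$, where $u\in H^{\on{even}}(X,\BZ)$ and
$h\in H^{\on{even}}(Z,\BZ)[t]$ satisfy $h(0)=u|_Z$. The projection formula and the identity
$j_*\alpha\cdot j_*\alpha'=j_*(e\alpha\alpha')$ show that
$$(u,h)\mapsto\mu^*u+j_*\left(\frac{h(t)-h(0)}{t}\Big|_{t=e}\right)$$
is a ring homomorphism to $H^{\on{even}}(X',\BZ)$.

\sssec{}

Let $x$ and $y$ be the Chern roots of $N$ and $T_{Z/B}$. Divide the formula for the Chern class of a blow-up
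(\cite[Theorem 15.4]{Fu}) by $c(T_B)$. It then says that $c(T_{X'/B})$ is the image of the pair
$$\Bigl(c(T_{X/B}),\ (1+t)\prod_i(1+x_i-t)\prod_l(1+y_l)\Bigr).$$
Let $h(t)$ be the result of evaluating $f$ on the homogeneous components of the second entry, with $\deg t=1$. We
obtain
$$f(T_{X'/B})-\mu^*f(T_{X/B})=j_*\left(\frac{h(t)-h(0)}{t}\Big|_{t=e}\right).$$

\sssec{}

For a polynomial $g$, the direct image of $g(e)$ along $\BP(N)\to Z$ is
$$\sum_i\frac{g(x_i)}{\prod_{j\neq i}(x_j-x_i)},$$
and this expression is a polynomial with integer coefficients if $g$ is. In our case
$$h(x_i)=f\bigl(x_i,(x_j-x_i)_{j\neq i},y\bigr),\qquad h(0)=f(x,y),$$
and
$$\sum_i\frac1{x_i\prod_{j\neq i}(x_j-x_i)}=\frac1{x_1\cdots x_r}.$$
So for $g=(h(t)-h(0))/t$ the direct image is $D_rf$. It remains to push forward to $B$.

\qed[Proposition~\ref{p:blowup}]

\section{There are no other invariants} \label{s:converse}

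Here we complete the proof of Theorem~\ref{t:main}, granting a statement of pure algebra.

\ssec{The algebraic statement}

\sssec{}

Let $\CA_n^k$ be the space of symmetric elements of $(a_1\cdots a_n)^{-1}\BQ[a_1,\dots,a_n]$ that are homogeneous
of degree $k$. Set
$$\beta(a):=\frac1{1-e^{-a}}-\frac12=\frac12\coth\frac a2=\sum_{i\geq0}\frac{B_{2i}}{(2i)!}\,a^{2i-1}.$$
Let $F^{\td}\in\CA_n^k$ be the component of degree $k$ of $\prod_i(\frac12+\beta(a_i))$. It corresponds to
$\td_{n+k}$. In Sects.~\ref{s:FE} and~\ref{s:three} we will prove:

\begin{thm} \label{t:FE}
Let $n\geq2$ and $k\geq0$. Every $F\in\CA^k_n$ with $\delta F=0$ has the form
$$F=\lambda F^{\td}+\sum_{i<j}R(a_i,a_j),\qquad\lambda\in\BQ,\quad R\in W_k,$$
where $R=0$ if $n\geq4$.
\end{thm}

\sssec{} \label{sss:two var}

For $j\geq2$, let $\Odd_j^k\subset\CA_j^k$ be the space of elements $Q$ that are odd in each variable and satisfy
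$\delta Q=0$. It is zero unless $k\equiv j\bmod2$.

\medskip

Let $E_k$ be the component of degree $k$ of $\beta(a)\beta(b)$. The addition formula for $\coth$ says that
$\delta(\beta(a)\beta(b))=-\frac14$. Hence $E_k\in\Odd^k_2$ for $k\neq0$. For even $k\geq0$, the polar part of any
element of $\CA^k_2$ is a multiple of $a^{k+1}/b+b^{k+1}/a$, and for $E_k$ the multiple is
$B_{k+2}/(k+2)!\neq0$. Therefore
\begin{equation} \label{e:two var}
\Odd_2^0=0,\qquad\Odd_2^k=\BQ E_k\oplus W_k\quad\text{for even }k>0.
\end{equation}
For the first equality, note that $E_0$ spans the elements of $\CA^0_2$ that are odd in each variable, and that
$\delta E_0\neq0$.

\ssec{Test objects}

\sssec{}

We treat conditions (i) and (iii) at the same time. In the first setting, a \emph{test object} is a family, and
fiber integrals are taken in $H^*(B,\BQ)$. In the second, it is a $G$-variety for some finite group $G$, and the
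integrals are taken in $H^*(G,\BZ)$.

\medskip

Fix one of the two settings. Call $f$ \emph{invariant} if its integral is unchanged by blow-ups of $n$-dimensional
test objects, and \emph{null} if its integral vanishes on all of them. Given Theorem~\ref{t:FE}, part (a) of the
next proposition shows that each of (i) and (iii) implies (iv). This finishes the proof of Theorem~\ref{t:main}.

\begin{prop} \label{p:test}
Let $n,k\geq0$, and let $f\in\BZ[c_1,\dots,c_n]$ be homogeneous of degree $n+k$.

\smallskip

\noindent{\em(a)} If $n\geq2$ and $f$ is invariant, then $\delta F=0$.

\smallskip

\noindent{\em(b)} If $f$ is null, then $f=0$.
\end{prop}

Part (b) should be compared with the independence theorems of \cite{Eb}. We will prove (b) for $n\leq1$, then
show that (b) in dimension $n-2$ implies (a) in dimension $n$, and finally that (a) implies (b) in the same
dimension.

\ssec{Proof of Proposition~\ref{p:test}}

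\sssec{} \label{sss:curves}

Part (b) is trivial for $n=0$. For $n=1$ we need one-dimensional test objects $C$ on which the classes
$\kappa_i:=\int_Cc_1^{i+1}$ with $0\leq i\leq k$ are non-zero.

\medskip

In the first setting, take the universal curve of large genus with a level structure. The classes $\kappa_i$ are
non-zero by \cite{Mi,Mo}.

\medskip

In the second setting, let $p$ be an odd prime, and take the smooth projective model of $v^p=u(u-1)$, with $\BZ/p$
acting on $v$ by a faithful character. Let $s\in H^2(\BZ/p,\BZ)$ be the class of this character. There are three
fixed points, with tangent weights $s$, $s$ and $-s/2$. By the localization formula,
$$\kappa_i\equiv\bigl(2+(-1/2)^i\bigr)\,s^i \pmod p.$$
This is non-zero for $0\leq i\leq k$ once $p$ is large.

\sssec{}

Now assume (b) in dimension $m=n-2$, and let $f$ be invariant. Write $D=D_2f(x_1,x_2;y)$.

\medskip

Let $Z$ be an $m$-dimensional test object, and let $L_1,L_2$ be (equivariant) line bundles on it, with first Chern
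classes $l_1,l_2$. Blow up the zero section in the projective completion of $L_1\oplus L_2$. By
Proposition~\ref{p:blowup} we get $\int_ZD(l_1,l_2;T)=0$, where $T$ is the relative tangent bundle of $Z$.

\medskip

We claim that, moreover,
\begin{equation} \label{e:generic}
\int_ZD(s_1+l_1,s_2+l_2;T)=0
\end{equation}
as a polynomial in the indeterminates $s_1,s_2$. In the first setting, replace $B$ by $B\times\BP^N\times\BP^N$ for
large $N$, and twist $L_i$ by $\CO(1)$ on the $i$-th new factor. In the second, replace $G$ by
$G\times(\BZ/N)^2$, and twist $L_i$ by a faithful character of the $i$-th new factor. The claim follows from the
K\"unneth formula. (In the second setting it shows that every coefficient of \eqref{e:generic} is divisible by
every $N$, and so is zero.)

\sssec{}

Write $D=\sum_dD^{(d)}$, where $D^{(d)}$ has degree $d$ in $y$. Taking $l_1=l_2=0$ in \eqref{e:generic}, we see
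that the coefficient in $D$ of each monomial in $x_1,x_2$ is null. By (b), we have $D^{(d)}=0$ for $d\geq m$.

\medskip

Let $d<m$. Take $B$ to be a point, or $G$ to be trivial. Let $Z=Y\times A$, where $Y$ is smooth, connected and
projective of dimension $d$, and $A$ is an abelian variety of dimension $m-d$ with an ample class $h$. Take
$l_i=t_ih$ with $t_i\in\BZ$. Then \eqref{e:generic} becomes
$$\Bigl(t_1\frac{\partial}{\partial s_1}+t_2\frac{\partial}{\partial s_2}\Bigr)^{m-d}\int_YD^{(d)}(s_1,s_2;T_Y)=0.$$
The integral is homogeneous in $s_1,s_2$ of degree $m+k-d\geq m-d$, and $t_1,t_2$ are arbitrary. Hence the integral
vanishes. The Chern numbers of $d$-folds are linearly independent (see \cite{Hi}), so $D^{(d)}=0$.

\medskip

Thus $D=0$, which proves (a) in dimension $n$.

\sssec{}

Finally, assume (a) in dimension $n\geq2$, and let $f$ be null. Then $f$ is invariant, so $F$ has the form given in
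Theorem~\ref{t:FE}. We must show that $\lambda=0$ and $R=0$.

\medskip

Let $F_{ij}\in\BZ$ be the coefficient of the monomial $a_1^ia_2^j$ in $F$. Take $C$ as in Sect.~\ref{sss:curves},
and form the external product $C\times C\times(\BP^1)^{n-2}$, in which the factors $\BP^1$ are constant, or carry
the trivial action. The integral of $f$ over it is
$$2^{n-2}\sum_{i,j\geq0}F_{ij}\cdot\kappa_i\times\kappa_j.$$
By the K\"unneth formula, $F_{ij}=0$ for all $i,j\geq0$. (In the second setting we find that $F_{ij}$ is divisible
by all large primes.)

\medskip

If $k$ is zero or odd, then $R=0$, and $F_{k0}$ is a non-zero multiple of $\lambda$. If $k>0$ is even, the
vanishing of the $F_{ij}$ says that
$$2^{2-n}\lambda E_k+R=\lambda'\cdot(a^{k+1}/b+b^{k+1}/a),$$
where $\lambda'$ is a non-zero multiple of $\lambda$. The left-hand side satisfies \eqref{e:period}. The function
$a^{k+1}/b+b^{k+1}/a$ violates \eqref{e:period} at $a=b=1$. Hence $\lambda=0$, and then $R=0$.

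\qed[Proposition~\ref{p:test}]

\section{Solution of the functional equation} \label{s:FE}

The goal of this section is to deduce Theorem~\ref{t:FE} from a statement about three variables.

\ssec{Odd solutions}

The following will be established in Sect.~\ref{s:three}:

\begin{thm} \label{t:three}
We have $\Odd_3^k=0$ for every odd $k\geq1$.
\end{thm}

\begin{cor} \label{c:many}
We have $\Odd_j^k=0$ for all $j\geq3$ and $k\geq0$.
\end{cor}

\begin{proof}
Let $Q\in\Odd_j^k$ be non-zero. By symmetry, it contains a monomial $a_1^{e_1}\cdots a_j^{e_j}$ with
$e_1\geq\dots\geq e_j$. The integer $k'=e_1+e_2+e_3$ is odd, and it is non-negative because $k\geq0$. The
coefficient of $a_4^{e_4}\cdots a_j^{e_j}$ in $Q$ is a non-zero element of $\Odd_3^{k'}$, which contradicts
Theorem~\ref{t:three}.
\end{proof}

\ssec{Decomposition into odd parts}

Let $n\geq2$, and let $F\in\CA_n^k$ satisfy $\delta F=0$.

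\begin{lem} \label{l:parity}
In every monomial of $F$, each exponent is either odd or zero.
\end{lem}

\begin{proof}
We display only the first two variables. Equation \eqref{e:FE} for the pairs $(a,b)$ and $(b-a,b)$ reads
$$F(a,b)=F(a,b-a)+F(a-b,b),\qquad F(b-a,b)=F(b-a,a)+F(-a,b).$$
Subtracting and using symmetry, we get
$$F(a,b)+F(-a,b)=F(a-b,b)+F(b-a,b).$$
The left-hand side is a polynomial in $a$, because the pole of $F$ at $a=0$ is simple. The identity says that it is
invariant under $a\mapsto a-b$. Hence it does not depend on $a$.
\end{proof}

\sssec{}

By the lemma and by symmetry, we can write uniquely
$$F=\sum_{I\subset\{1,\dots,n\}}F_{|I|}(a_I),$$
where $F_j\in\CA_j^k$ is odd in each of its $j$ variables. Note that $F_j=0$ unless $j\equiv k\bmod 2$, and that
$F_0=0$ unless $k=0$.

\medskip

Fix $J\subset\{3,\dots,n\}$ and apply $\delta$ to the four terms with $I\cap\{3,\dots,n\}=J$. The term with $I=J$
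is reproduced. The terms with $I=J\cup\{1\}$ and $I=J\cup\{2\}$ together give
$$F_{|J|+1}(a_1-a_2,a_J)+F_{|J|+1}(a_2-a_1,a_J)=0.$$
The contributions of different sets $J$ have different parities in $a_3,\dots,a_n$, so each of them vanishes. We
obtain
\begin{equation} \label{e:recursion}
\delta F_{j+2}(a_1,a_2,a_3,\dots,a_{j+2})=-F_j(a_3,\dots,a_{j+2}),\qquad0\leq j\leq n-2.
\end{equation}

\ssec{Proof of Theorem~\ref{t:FE}}

\sssec{}

By Sect.~\ref{sss:Todd} we are free to subtract a multiple of $F^{\td}$ from $F$. The part $F^{\td}_j$ is the
component of degree $k$ of $2^{j-n}\beta(a_1)\cdots\beta(a_j)$. We claim that we can arrange that
\begin{equation} \label{e:normalized}
F_0=F_1=0,\qquad F_2\in W_k.
\end{equation}

If $k=0$, we make $F_0=0$. Then $F_2\in\Odd_2^0=0$, by \eqref{e:recursion} and \eqref{e:two var}.

\smallskip

If $k$ is odd, then $F_0=F_2=0$, and we make $F_1=0$ using the fact that $B_{k+1}\neq0$.

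\smallskip

If $k>0$ is even, then $F_0=F_1=0$ and $F_2\in\Odd_2^k$, and we use \eqref{e:two var}.

\sssec{}

Next we reduce to the case $F_2=0$. We may assume that $k$ is even.

\medskip

If $n\leq3$, we subtract $\sum_{i<j}F_2(a_i,a_j)$ from $F$. This is a solution of \eqref{e:FE} by
Theorem~\ref{t:additive}.

\medskip

If $n\geq4$, we claim that $F_2$ is already zero. We have $\delta F_4=-F_2(a_3,a_4)$, and the right-hand side is a
polynomial. So the coefficient of $a_4^{-1}$ in $F_4$ belongs to $\Odd_3^{k+1}$, and vanishes by
Theorem~\ref{t:three}. By symmetry, $F_4$ is a polynomial. Since it is odd in $a_1$, the polynomial $\delta F_4$
vanishes at $a_1=a_2=0$. Hence $F_2=0$.

\sssec{}

We now have $F_0=F_1=F_2=0$. If $F\neq0$, let $j\geq3$ be minimal with $F_j\neq0$. By \eqref{e:recursion} we have
$F_j\in\Odd_j^k$, which contradicts Corollary~\ref{c:many}.

\qed[Theorem~\ref{t:FE}]

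\section{Proof of Theorem~\ref{t:three}} \label{s:three}

Throughout this section we extend scalars from $\BQ$ to $\BC$ in the spaces $\Odd_j^k$ and $W_k$.

\ssec{Odd solutions as modular symbols}

\sssec{}

Let $n\in\{2,3\}$. Let $\Lambda_0$ be the lattice with basis $a_1,\dots,a_n$, and let $V=\Lambda_0\otimes\BQ$. We
orient $V$ by this basis, and we write $\on{sgn}(v)=\pm1$ for the orientation of a basis $v=(v_1,\dots,v_n)$. The
group $GL(V)$ acts on the field $K=\BC(a_1,\dots,a_n)$.

\medskip

Let $\St(V)$ be the Steinberg module, i.e., the top reduced homology of the Tits building of $V$. Every basis $v$
of $V$ defines an apartment class $[v_1,\dots,v_n]\in\St(V)$, which depends only on the lines $\BQ v_i$. We will
use the following presentation, due to Bykovskii \cite{By} (see also \cite[Theorem B]{CP}):

\begin{thm} \label{t:Byk}
Let $\Lambda\subset V$ be a lattice. Then $\St(V)$ is generated by the classes of the bases of $\Lambda$. The
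defining relations say that $[v_1,\dots,v_n]$ is alternating, that it is unchanged under $v_i\mapsto-v_i$, and that
$$[v_1,v_2,\dots]=[v_1+v_2,v_2,\dots]+[v_1,v_1+v_2,\dots].$$
\end{thm}

\sssec{}

Let $Q\in\Odd_n^k$. It satisfies \eqref{e:period} in its first two variables. So for every lattice $\Lambda$ there
is a homomorphism
$$\Phi_{Q,\Lambda}:\St(V)\to K,\qquad[v_1,\dots,v_n]\mapsto\on{sgn}(v)\,Q(v_1,\dots,v_n)
\quad\text{for bases $v$ of $\Lambda$.}$$
For $g\in GL(V)$ we have
\begin{equation} \label{e:equiv}
\Phi_{Q,g\Lambda}(g\xi)=\on{sgn}(\det g)\cdot g\,\Phi_{Q,\Lambda}(\xi).
\end{equation}

\sssec{}

Theorem~\ref{t:three} is the combination of the next two assertions. Indeed, if $Q\in\Odd_3^k$ is a polynomial,
then $\Phi_{Q,\Lambda_0}$ is an $SL_3(\BZ)$-equivariant map from $\St(V)$ to $\on{Sym}^k(\BC^3)$, and its value on
$[a_1,a_2,a_3]$ is $Q$.

\begin{prop} \label{p:no poles}
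For odd $k\geq1$, every element of $\Odd_3^k$ is a polynomial.
\end{prop}

\begin{prop} \label{p:SL3}
For odd $k\geq1$ we have $\on{Hom}_{SL_3(\BZ)}\bigl(\St(\BQ^3),\on{Sym}^k(\BC^3)\bigr)=0$.
\end{prop}

Proposition~\ref{p:SL3} is treated in Appendix~\ref{s:SL3}. We now turn to Proposition~\ref{p:no poles}.

\ssec{Hecke operators and residues}

\sssec{}

For a prime $p$ and $Q\in\Odd_n^k$ set
$$T_pQ:=\sum_{\Lambda}\Phi_{Q,\Lambda}[a_1,\dots,a_n]\in K,$$
where $\Lambda$ runs over the sublattices of index $p$ in $\Lambda_0$. This function is homogeneous of degree $k$.

\medskip

By \eqref{e:equiv}, the homomorphism $\sum_\Lambda\Phi_{Q,\Lambda}$ sends the class of any basis $v$ of
$\Lambda_0$ to $\on{sgn}(v)\,(T_pQ)(v)$. The relations in $\St(V)$ now show that $T_pQ$ is symmetric, is odd in
each variable, and satisfies $\delta(T_pQ)=0$. Its poles are simple and lie along rational hyperplanes.

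\sssec{}

Define the residue map
$$\rho:\Odd_3^k\to\Odd_2^{k+1},\qquad(\rho Q)(a_2,a_3):=(a_1Q)|_{a_1=0}.$$
By symmetry, its kernel consists of the polynomials in $\Odd^k_3$.

\begin{lem} \label{l:residue}
The operator $T_p$ preserves $\Odd_3^k$, and $\rho\circ T_p=(T_p+p)\circ\rho$.
\end{lem}

\begin{proof}
Let $0\neq v\in V$. Orient $V/\BQ v$ so that $v$, followed by a positive basis of the quotient, is a positive basis
of $V$. For $\phi\in K$ with at most a simple pole along $v=0$, put $\on{res}_v\phi=(v\phi)|_{v=0}$.

\medskip

The building of $V$ is the incidence graph of lines and planes. Recording the edges of a cycle at the vertex
$\BQ v$ defines a homomorphism
$$\partial_v:\St(V)\to\St(V/\BQ v).$$
It sends $[v,w,w']$ to $[\bar w,\bar w']$, and it kills the apartments that do not contain the line $\BQ v$.

\medskip

Suppose that $v$ is primitive in a lattice $\Lambda$, and let $\bar\Lambda$ be the image of $\Lambda$ in
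$V/\BQ v$. Then
\begin{equation} \label{e:res}
\on{res}_v\circ\,\Phi_{Q,\Lambda}=\Phi_{\rho Q,\bar\Lambda}\circ\partial_v.
\end{equation}
Indeed, it is enough to check this on bases of $\Lambda$. If the basis does not contain $\pm v$, both sides vanish.
Otherwise we can assume that it begins with $v$, and the equality is the definition of $\rho$.

\medskip

By \eqref{e:res}, the function $\Phi_{Q,\Lambda}[a_1,a_2,a_3]$ has poles only along the hyperplanes $a_i=0$. Hence
$T_pQ\in\Odd_3^k$.

\medskip

Now compute the residue along $a_1=0$. There are $p+1$ sublattices of index $p$ that contain $a_1$. Their images
are the sublattices of index $p$ in $\bar\Lambda_0$, so together they contribute $T_p(\rho Q)$. For each of the
other $p^2$ sublattices, the primitive vector is $v=pa_1$ and $\bar\Lambda=\bar\Lambda_0$. Since
$\on{res}_{a_1}=p^{-1}\on{res}_v$, each of them contributes $p^{-1}\rho Q$.
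\end{proof}

\ssec{Hecke operators in two variables}

Let $m\geq2$ be even. We describe the operators $T_p$ on the two summands of $\Odd_2^m=\BC E_m\oplus W_m$.

\sssec{} \label{sss:ES}

For $h\in S_{m+2}$, let $r(h)$ be the part of the polynomial
$$\int_0^{i\infty}h(\tau)(\tau a+b)^m\,d\tau$$
that is odd in $a$. The Eichler--Shimura theorem says that $r:S_{m+2}\to W_m$ is an isomorphism (see
\cite[Sect. 1.1]{KZ}).

\medskip

Under this isomorphism, our $T_p$ is the classical Hecke operator. This is the usual description of the Hecke
action on modular symbols (\cite{Ma}). Namely, let $(u,v)$ be a positive basis of a sublattice $\Lambda$ of index
$p$. A fractional-linear substitution turns $\int_0^{i\infty}h(\tau)(\tau u+v)^m\,d\tau$ into the integral of
$h_\Lambda(\tau)(\tau a+b)^m\,d\tau$ from the cusp defined by $v$ to the cusp defined by $u$, where $h_\Lambda$ is
the term of $T_ph$ indexed by $\Lambda$. One then sums over $\Lambda$, and notes that the construction commutes
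with $a\mapsto-a$.

\sssec{}

The three sublattices of index $2$ give
$$(T_2Q)(a,b)=Q(2a,b)+Q(a,2b)+Q(2a,a+b)+Q(a+b,2b).$$
Apply this formula to $Q=4\beta(a)\beta(b)=xy$, where $x=\coth\frac a2$ and $y=\coth\frac b2$. Since
$2\beta(2a)=\frac12(x+x^{-1})$ and $2\beta(a+b)=\frac{xy+1}{x+y}$, the result is
$$xy+\tfrac12(x+x^{-1})(y+y^{-1})+1=Q(a,b)+2\,Q(2a,2b)+1.$$
Therefore
\begin{equation} \label{e:Eis eigen}
T_2E_m=(1+2^{m+1})E_m.
\end{equation}

\begin{lem} \label{l:Hecke stable}
Let $I\subset\Odd_2^m$ be a subspace stable under all $T_p$. Suppose that the coefficient of $a^{m-1}b$ vanishes in
every element of $I$. Then $I=0$.
\end{lem}

\begin{proof}
If $I\cap W_m\neq0$, then by Sect.~\ref{sss:ES} it contains $r(h)$ for a normalized Hecke eigenform $h$. In
particular $m\geq10$. The coefficient of $a^{m-1}b$ in $r(h)$ is
$$m\int_0^{i\infty}h(\tau)\tau^{m-1}\,d\tau=\frac{i^m\,m!}{(2\pi)^m}\,L(h,m).$$
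By Hecke's bound, the $N$-th Fourier coefficient of $h$ is $O(N^{m/2+1})$. As $m>m/2+2$, the Euler product for
$L(h,m)$ converges absolutely, so $L(h,m)\neq0$. This is a contradiction. Thus $I\cap W_m=0$.

\medskip

Suppose that $I\neq0$. Then it contains an element $E_m+R$ with $R\in W_m$. By \eqref{e:Eis eigen},
$$(T_2-1-2^{m+1})R\in I\cap W_m=0.$$
Now $1+2^{m+1}$ is not an eigenvalue of $T_2$ on $S_{m+2}$. Indeed, the $2^j$-th coefficient of a corresponding
normalized eigenform would be $\sigma_{m+1}(2^j)$, against Hecke's bound. Hence $R=0$ and $E_m\in I$. But the
coefficient of $a^{m-1}b$ in $E_m$ is $B_m/(12\cdot m!)\neq0$.
\end{proof}

\ssec{Proof of Proposition~\ref{p:no poles}}

Put $m=k+1$ and $I=\rho(\Odd_3^k)\subset\Odd_2^m$. By Lemma~\ref{l:residue}, the space $I$ is stable under all
$T_p$.

\medskip

Let $Q\in\Odd_3^k$. The coefficient of $a_3^k$ in $Q$ belongs to $\Odd_2^0$, which is zero by \eqref{e:two var}.
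In particular, the monomial $a_1^{-1}a_2a_3^k$ does not occur in $Q$. This means that $a_2a_3^{m-1}$ does not occur
in $\rho Q$. By symmetry and Lemma~\ref{l:Hecke stable}, we get $I=0$.

\qed[Proposition~\ref{p:no poles}]

\section{The elliptic genus and arbitrary birational maps} \label{s:elliptic}

We now locate the classes $\kappa_R$ inside the elliptic genus of a family, and use this to prove
Theorem~\ref{t:strong}.

\ssec{The cuspidal part of the elliptic genus}

\sssec{}

Let $\partial=q\,\frac{d}{dq}$, and for even $l\geq2$ let $\BG_l=-\frac{B_l}{2l}+\sum_{N\geq1}\sigma_{l-1}(N)q^N$.
Consider the theta function
$$\theta(x)=\sum_{j\in\BZ}(-1)^jq^{(j+1/2)^2/2}e^{(j+1/2)x}.$$
It satisfies (see \cite{Za})
\begin{equation} \label{e:theta}
\theta''=2\,\partial\theta,\qquad\theta(x)=\theta'(0)\,x\,\exp\Bigl(-2\sum_l\BG_l\frac{x^l}{l!}\Bigr).
\end{equation}

The elliptic class of a vector bundle with Chern roots $a_i$ is
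$$\on{Ell}:=\prod_i\frac{a_i\,\theta(a_i+z)}{\theta(a_i)}.$$
For a family $\pi:X\to B$, let $e_k(X/B)\in H^{2k}(B,\BQ)[\![q]\!]$ be the coefficient of $z^2$ in the component of
degree $2k$ of $\pi_*\on{Ell}(T_{X/B})$. In this subsection $S_w$ denotes cusp forms with rational coefficients.

\begin{thm} \label{t:elliptic}
Let $k\geq4$ be even, and let $w=k+2$. Then
$$e_k(X/B)\in H^{2k}(B,\BQ)\otimes\bigl(S_w\oplus\BQ\,\BG_w\oplus\BQ\,\partial\BG_k\bigr).$$
There is an isomorphism $S_w^*\to W_k$, $\phi\mapsto R_\phi$, such that for every family, the value of $\phi$ on
the $S_w$-component of $e_k(X/B)$ is $\kappa_{R_\phi}(X/B)$.
\end{thm}

\begin{proof}
Put $\zeta=\theta'/\theta$ and $\eta=\theta''/(2\theta)$. The coefficient of $z^2$ in $\on{Ell}$ is
$$c_n\cdot\Bigl(\sum_{i<j}\zeta(a_i)\zeta(a_j)+\sum_i\eta(a_i)\Bigr).$$
By \eqref{e:theta}, the component of degree $k$ of $\eta(a)$ is $-2\,\partial\BG_k\cdot a^k/k!$. That of
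$\zeta(a)\zeta(b)$ is
\begin{equation} \label{e:zeta zeta}
-\frac{2\,\BG_w}{(k+1)!}\Bigl(\frac{a^{k+1}}b+\frac{b^{k+1}}a\Bigr)
+4\sum_{l+l'=w}\BG_l\BG_{l'}\frac{a^{l-1}b^{l'-1}}{(l-1)!\,(l'-1)!}.
\end{equation}
The series $\partial\BG_k+2k\,\BG_2\BG_k$ is a modular form, while $\partial\BG_k$ is not. This gives the first
assertion.

\medskip

Let $\CR(a,b)$ be the $S_w$-component of \eqref{e:zeta zeta}. It is a symmetric polynomial with coefficients in
$S_w$, odd in each variable. The $S_w$-component of $e_k(X/B)$ is $\pi_*\bigl(c_n\sum_{i<j}\CR(a_i,a_j)\bigr)$.

\medskip

For $a+b+c=0$ we have the classical identity
$$\bigl(\zeta(a)+\zeta(b)+\zeta(c)\bigr)^2=\wp(a)+\wp(b)+\wp(c),$$
where $\wp+\zeta'$ depends only on $q$. Since $2\eta=\zeta^2+\zeta'$, it says that
$$\zeta(a)\zeta(b)+\zeta(b)\zeta(c)+\zeta(c)\zeta(a)+\eta(a)+\eta(b)+\eta(c)$$
depends only on $q$. Taking the $S_w$-component in degree $k$, we see that $\CR$ satisfies \eqref{e:period 3}. So
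$R_\phi:=\phi(\CR)$ lies in $W_k$.

\medskip

The modular forms of weight $w$ are spanned by $\BG_w$ and the products $\BG_l\BG_{l'}$ with $l,l'\geq4$
(\cite{KZ}; see also \cite{BI}). Hence the coefficients of $\CR$ span $S_w$, and $\phi\mapsto R_\phi$ is injective.
It is bijective since $\dim W_k=\dim S_w$.
\end{proof}

\sssec{}

Two families $X$ and $X'$ are \emph{K-equivalent over $B$} if there is a smooth variety $Y$ with projective
birational $B$-morphisms to $X$ and $X'$ such that $K_{Y/X}=K_{Y/X'}$. The variety $Y$ need not be smooth over $B$.

\begin{cor} \label{c:K}
In any relative dimension, families that are K-equivalent over $B$ have the same classes
$\kappa_R\in H^{2k}(B,\BQ)$.
\end{cor}

\begin{proof}
We may assume that the exceptional divisors on $Y$ have simple normal crossings. The change of variables formula
(\cite[Theorem 3.5]{BL} combined with weak factorization; see also \cite{Wa}) says that $\on{Ell}(T_X)$ is the
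direct image of a class that depends only on $Y$ and the divisor $K_{Y/X}$. For quasi-projective $X$, it is
obtained by restriction from a compactification of $Y\to X$.

\medskip

Hence $\on{Ell}(T_X)$ and $\on{Ell}(T_{X'})$ have the same direct image in $B$. The class $\on{Ell}(T_B)$ becomes
invertible once we invert $z$. Dividing by it, we get $e_k(X/B)=e_k(X'/B)$. Now apply Theorem~\ref{t:elliptic}.
\end{proof}

\ssec{Proof of Theorem~\ref{t:strong}}

\sssec{}

Clearly (v) implies (i). The Todd class satisfies (v), by the Grothendieck--Riemann--Roch theorem and the fact that
$R\mu_*\CO_Y=\CO_X$ for a proper birational morphism $\mu:Y\to X$ of smooth varieties. So it remains to prove (v)
for $n=2$ and $f=f_R$.

\medskip

Recall that the Kodaira dimension is constant in a family of surfaces. It is the same for $X$ and $X'$. We will
use the relative cone theorem and the classification of extremal rays on surfaces, see \cite{KM}.

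\sssec{} \label{sss:contract}

Suppose that a $K_X$-negative extremal ray $\ell$ of $\overline{NE}(X/B)$ contains a $(-1)$-curve $C$ of some
fiber. Let $\Sigma$ be the connected component of the relative Hilbert scheme that contains $C$.

\medskip

A curve parametrized by $\Sigma$ has canonical degree $-1$, and all its components lie in $\ell$. So it is reduced
and irreducible, and hence is again a $(-1)$-curve. Since $\CO_{\BP^1}(-1)$ has no cohomology, $\Sigma$ is finite
and \'etale over $B$.

\medskip

Assume that the curves of $\Sigma$ lying in any one fiber are disjoint. Then Castelnuovo's contraction, performed
in the family, presents $X$ as $\Bl_\Sigma X_1$ for a family of surfaces $X_1\to B$. By Theorem~\ref{t:additive},
$\kappa_R(X_1/B)=\kappa_R(X/B)$.

\sssec{}

Suppose that the fibers have non-negative Kodaira dimension. Then every irreducible curve of negative canonical
degree in a fiber is a $(-1)$-curve, and any two such curves are disjoint. Repeating Sect.~\ref{sss:contract}, we
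reduce to the case when $K_X$ and $K_{X'}$ are nef over $B$.

\medskip

By the negativity lemma (\cite[Lemma 3.39]{KM}), the families $X$ and $X'$ are then K-equivalent over $B$. We
conclude by Corollary~\ref{c:K}.

\sssec{}

Suppose now that the fibers have Kodaira dimension $-\infty$. We will show that $\kappa_R(X/B)=0$.

\medskip

The fibers have $p_g=0$. By the Hodge index theorem, the monodromy on $H^2(X_b,\BQ)$ is finite. Pullback to a
finite \'etale cover of $B$ is injective on rational cohomology, so we may assume that this monodromy is trivial.
By the global invariant cycle theorem and the Lefschetz $(1,1)$-theorem, $\on{Pic}(X)\otimes\BQ$ then surjects onto
$H^2(X_b,\BQ)$. Hence $N_1(X_b)\to N_1(X/B)$ is injective for every $b$.

\medskip

Choose a $K_X$-negative extremal ray $\ell$ over $B$. It is spanned by a curve in some fiber $X_b$, and is extremal
on $X_b$. If this is a $(-1)$-curve, then $\Sigma$ has degree one over $B$, because a $(-1)$-curve is determined by
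its cohomology class. We contract it as in Sect.~\ref{sss:contract} and start again. After finitely many steps we
are in one of the following two cases.

\sssec{}

In the first case, $X_b$ is a $\BP^1$-bundle over a curve, and $\ell$ is spanned by the class $\gamma$ of the
ruling. The lines of the ruling deform to the nearby fibers, so every fiber carries an effective divisor of class
$\gamma$. Its components lie in $\ell$, and so have square zero. Thus on every fiber $\gamma$ is nef, with
$\gamma^2=0$ and $K\cdot\gamma=-2$. As $b_2=2$, it defines a $\BP^1$-bundle structure on every fiber.

\medskip

The relative Hilbert scheme $Y$ of the curves of class $\gamma$ is therefore a family of curves over $B$, and
$X\to Y$ is a smooth $\BP^1$-fibration. The Chern roots of $T_{X/B}$ are $a=c_1(T_{X/Y})$ and a class $b$ that comes
from $Y$. The polynomial $f_R=ab\,R(a,b)$ is even in $a$, and even powers of $a$ have zero integral along a
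$\BP^1$-fibration. Hence $\kappa_R(X/B)=0$.

\sssec{}

In the second case, $X_b=\BP^2$. Then $X\to B$ is a $\BP^2$-bundle, and $\kappa_R$ comes from a class in
$H^*(BPGL_3,\BQ)$. By localization, the restriction of this class to the maximal torus is
$$R(t_2-t_1,t_3-t_1)+R(t_1-t_2,t_3-t_2)+R(t_1-t_3,t_2-t_3).$$
This vanishes by \eqref{e:period 3}. Since restriction to the maximal torus is injective, $\kappa_R(X/B)=0$.

\qed[Theorem~\ref{t:strong}]

\appendix

\section{Proof of Proposition~\ref{p:SL3}} \label{s:SL3}

The proposition is contained in the known computation of the cohomology of $SL_3(\BZ)$, see \cite{BHHM}. We recall
the part of the argument that we need.

\ssec{Reduction to the boundary}

\sssec{}

Put $\Gamma=SL_3(\BZ)$ and $\BV=\on{Sym}^k(\BC^3)$. Let $\mathcal S=\Gamma\backslash SL_3(\mathbb R)/SO(3)$, which
is an oriented orbifold of dimension $5$. Borel--Serre duality (\cite{BS}) and Poincar\'e duality give
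$$\on{Hom}_\Gamma(\St(\BQ^3),\BV)=H_0(\Gamma,\St(\BQ^3)\otimes\BV^*)^*\simeq H^3(\Gamma,\BV^*)^*
\simeq H^2_c(\mathcal S,\BV).$$

\sssec{}

Let $\partial\mathcal S$ be the boundary of the Borel--Serre compactification. We have an exact sequence
$$H^1(\partial\mathcal S,\BV)\to H^2_c(\mathcal S,\BV)\to H^2(\mathcal S,\BV).$$
Classes in the image of the second map are represented by square-integrable harmonic forms.

\medskip

For $k\geq1$, the representation $\BV$ is not self-dual, i.e., it is not isomorphic to its twist by the Cartan
involution. By \cite[Chapter II, Proposition 6.12]{BW}, unitary representations have no $(\mathfrak g,K)$-cohomology
with coefficients in such a $\BV$. Hence there are no non-zero forms as above, and the second map vanishes. It
remains to show that $H^1(\partial\mathcal S,\BV)=0$.

\ssec{The boundary}

\sssec{}

Let $\Gamma_0$ be the group of upper triangular matrices in $\Gamma$. Let $\Gamma_1$ and $\Gamma_2$ be the standard
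parabolic subgroups with blocks $(2,1)$ and $(1,2)$. The Mayer--Vietoris sequence for the two closed faces of
$\partial\mathcal S$ contains
$$H^0(\Gamma_0,\BV)\to H^1(\partial\mathcal S,\BV)\to H^1(\Gamma_1,\BV)\oplus H^1(\Gamma_2,\BV).$$
The unipotent part of $\Gamma_0$ fixes only the line of weight $(k,0,0)$. Since $k$ is odd, the element
$\epsilon=\on{diag}(-1,-1,1)$ acts on this line by $-1$. So the first term vanishes.

\sssec{}

For $i=1,2$ we have $\Gamma_i=\BZ^2\rtimes GL_2(\BZ)$. It suffices to show that the groups
$$H^0\bigl(GL_2(\BZ),H^1(\BZ^2,\BV)\bigr)\quad\text{and}\quad H^1\bigl(GL_2(\BZ),H^0(\BZ^2,\BV)\bigr)$$
vanish.

\medskip

By the theorems of van Est and Kostant, $H^1(\BZ^2,\BV)$ is the irreducible representation of the Levi subgroup
with highest weight $(k,-1,1)$ for $i=1$, and $(-1,k+1,0)$ for $i=2$. In both cases it has dimension $k+2>1$, so it
has no $SL_2(\BZ)$-invariants.

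\medskip

The representation $H^0(\BZ^2,\BV)$ has highest weight $(k,0,0)$. For $i=1$, the element $\epsilon$ is central in
$GL_2(\BZ)$ and acts on it by $-1$, so all its cohomology vanishes. For $i=2$ it is one-dimensional, with trivial
action of $SL_2(\BZ)$, and $H^1(SL_2(\BZ),\BC)=0$.

\qed[Proposition~\ref{p:SL3}]

\end{document}
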